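\documentclass[11pt]{amsart}
\usepackage[top=30mm,right=25mm,bottom=30mm,left=25mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,array,enumitem,hyperref}

\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Trace}{Trace}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\FT}{FT}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Pf}{Pf}
\DeclareMathOperator{\Lie}{Lie}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\Fbar}{\overline{\mathbb{F}_p}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cX}{\mathcal{X}}

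\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{crl}[thm]{Corollary}

\begin{document}

\title{Exponential Sums and Finite Orthogonal and Exceptional Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every power $q$ of a prime $p$, we write down one-parameter families of exponential sums in characteristic $p$ whose geometric monodromy groups are $G_2(q)$, ${}^3D_4(q)$, $F_4(q)$, $E_6(q)$, ${}^2E_6(q)$, $E_7(q)$, $E_8(q)$, and the simple orthogonal groups over $\F_q$ in dimension at least $7$. All of them are given by one formula, which involves the cubic norm of a Jordan algebra. Except for $G_2$ in characteristic $3$, and $F_4$ and the odd-dimensional orthogonal groups in characteristic $2$, the monodromy representation is the minimal representation of the group. The proof uses Shintani descent to show that the Fourier transform of a certain local system coming from the Lang torsor has rank one.
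\end{abstract}

\maketitle

\textbf{2020 Mathematics Subject Classification:} Primary 11T23, Secondary 14F20, 20C33, 20G41

\textbf{Keywords:} Exponential Sums, Monodromy Groups, Exceptional Groups of Lie Type, Minimal Representations, Shintani Descent.

\tableofcontents

\subsection*{Introduction}

Let $q$ be a power of a prime $p$. As conjectured by Abhyankar \cite{Ab57} and proved by Raynaud \cite{Ray}, every finite group generated by its Sylow $p$-subgroups is the Galois group of an \'etale cover of $\A^1/\Fbar$. Harbater \cite{Har} settled the case of an arbitrary affine curve. These proofs produce no formulas. Katz and Tiep \cite[Introduction]{KT2} have therefore asked for more: given such a group and a complex representation of it, write down a local system with this monodromy, preferably as a simple family of exponential sums.

Their program has been carried out for special linear groups \cite{KT1}, for unitary groups and odd-characteristic symplectic groups \cite{KT9,KT3}, for extraspecial normalizers \cite{KT4,Lee2}, and for many sporadic groups \cite{KRLT}. The main tool is the theory of hypergeometric sheaves, and Lee \cite{Lee1} has listed all the hypergeometric sheaves that belong to $\mathrm{PSL}_n(q)$, $n\geq 3$. This tool cannot reach the other groups of Lie type. By \cite{KT2}, if an irreducible hypergeometric sheaf has a finite almost quasisimple monodromy group of Lie type, then apart from finitely many cases the simple group is linear, unitary or symplectic. Katz \cite{K-ERS} has proposed sums for the Suzuki and small Ree groups, see also \cite{AKNOT}. For the orthogonal groups and the remaining exceptional groups we know of no earlier family of sums, even a conjectural one, which realizes them in an irreducible representation for general $q$.

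In this paper we construct such families. Choose a row of Table \ref{tab}. It specifies a group $\Gamma$, a cubic form $N$ in $d$ variables, a permutation $\gamma$ of the variables, and a degree $D$. In the first six rows, let $\langle a,x\rangle=\sum_i a_ix_i$. The last three rows arise from earlier ones by setting some variables equal ($x_1=x_{-1}$, $A=A^t$, and $x_0=x_1=x_{-1}$, respectively), and there $\langle a,x\rangle$ is the restricted pairing. For instance $\langle a,x\rangle=3ax$ for $G_2$. We call $p$ \emph{admissible} if the pairing is nondegenerate modulo $p$. This only excludes $p=2$ for $\Omega_{2n+1}$ and $F_4$, and $p=3$ for $G_2$. Let $\chi$ be the trivial multiplicative character if $d$ is odd, and the quadratic character if $d$ is even. Writing $x^{(q)}=(x_i^q)_i$, put
\[
f(y,x)=y^{q^2-q+1}+y^{2-q}N(x)-y\langle \gamma x^{(q)},x\rangle .
\]
For a finite extension $k$ of $\F_q$ and $t\in k$, $a\in k^d$, our sums are
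\[
S_k(t,a)=\sum_{y\in k^\times,\ x\in k^d}\chi_k(y)\,\psi_k\bigl(f(y,x)+ty+y\langle a,x\rangle\bigr).
\]
We call $a\in\Fbar^{\,d}$ \emph{regular} if its coordinates are linearly independent over $\F_{q^2}$ (over $\F_{q^6}$ in the case of ${}^3D_4$).

\begin{table}[ht]
\small
\renewcommand{\arraystretch}{1.5}
\begin{tabular}{|l|c|l|l|l|}
\hline
$\Gamma$ & $d$ & $N$ & $\gamma$ & $D$\\ \hline
$\mathrm{P}\Omega^\epsilon_{2n}(q)$, $n\geq4$ & $2n-5$ & $x_0\sum_{i=1}^{n-3}x_ix_{-i}$ & see below & $\frac{(q^n-\epsilon)(q^{n-1}+\epsilon q)}{q^2-1}$\\
${}^3D_4(q)$ & $3$ & $x_0x_1x_{-1}$ & $3$-cycle & $q^5-q^3+q$\\
$E_6(q)$ & $9$ & $\det A$ & $A\mapsto A^t$ & $q(q^4+1)(q^6+q^3+1)$\\
${}^2E_6(q)$ & $9$ & $\det A$ & $1$ & $q(q^4+1)(q^6-q^3+1)$\\
$E_7(q)$ & $15$ & $\Pf M$ & $1$ & $\frac{q(q^6+1)(q^{14}-1)}{q^4-1}$\\
$E_8(q)$ & $27$ & $\det A+\det B+\det C-\mathrm{tr}\,ABC$ & $1$ & $\frac{q(q^{10}+1)(q^{24}-1)}{q^6-1}$\\ \hline
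$\Omega_{2n+1}(q)$, $n\geq3$ & $2n-4$ & $x_0(x_1^2+\sum_{i=2}^{n-2}x_ix_{-i})$ & $1$ & $\frac{q^{2n}-1}{q^2-1}$\\
$F_4(q)$ & $6$ & $\det A$, $A$ symmetric & $1$ & $q^8+q^4+1$\\
$G_2(q)$ & $1$ & $x^3$ & $1$ & $q^3\pm1$\\ \hline
\end{tabular}
\medskip
\caption{$A,B,C$ are $3\times3$ matrices and $M$ is an alternating $6\times6$ matrix. In the first row, $\gamma=1$ if $\epsilon=(-1)^n$, and otherwise $\gamma$ exchanges $x_1$ and $x_{-1}$. In the last row the sign is given by $q\equiv\pm1 \bmod 3$. The groups $\Gamma$ are the simple groups, except for $G_2(2)$.}\label{tab}
\end{table}

Our main result, Theorem \ref{main}, is the following. \emph{If $p$ is admissible and $a$ is regular, then the local system on $\A^1$ defined by $t\mapsto S_k(t,a)$, taken modulo its constant part, is geometrically irreducible of rank $D$, and its geometric monodromy group is $\Gamma$.} The monodromy representation is the minimal one. For $q>3$, the group $\Gamma$ has no nontrivial representation of degree less than $D$ \cite{Lub,TZ}. Theorem \ref{formula} gives an exact expression for $S_k(t,a)$ in terms of character values of $\Gamma$. In the three inadmissible cases, Theorem \ref{folded} realizes $\Gamma$ by a specialization of the same sums, in a faithful representation which we do not claim to be irreducible. As an example, for $p\neq3$ the sums
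\[
t\longmapsto\sum_{y\in k^\times,\ x\in k}\psi_k\bigl(y^{q^2-q+1}+y^{2-q}x^3-3yx^{q+1}+xy+ty\bigr)
\]
have monodromy group $G_2(q)$. In the same way, $E_8(2)$ is obtained from a polynomial of degree $4$ in $28$ variables. Among the groups of Lie type not covered by the work cited above, we leave out only the Suzuki and Ree groups and $\Sp_4(2^n)$.

Several ingredients are borrowed. Nori \cite{No} used the Lang torsor to realize finite groups of Lie type as Galois groups over $\A^1$, so the existence of covers with these groups is not the issue here. What is new is that the local system attached to the minimal representation is a family of exponential sums. The cubic term comes from the Schr\"odinger model of minimal representations, developed over local fields by Kazhdan \cite{Kaz} and Kazhdan--Savin \cite{KS}, see also \cite{KP}, and for the Lie algebra $G_2$ by Gelfand \cite{Gel}. We derive the part of this model that we need over finite fields. The passage from $\Gamma$ to groups over larger fields rests on the theory of Shintani descent \cite{DM,Sh1,Sh2}. Finally, setting $d=0$ in our formula gives back the sums $\sum_y\psi_k(y^{q^2-q+1}+ty)$, which are known to belong to $\SU_3(q)$, cf.\ \cite{Gr,KT4}.

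Section 1 collects the results we quote. In section 2 we choose a Frobenius map which rotates a system of twelve unipotent subgroups, and we restrict the Lang torsor to the product of two adjacent ones. In section 3 we find the wild inertia group of this cover along a line, and deduce that its monodromy group is $\Gamma$. Section 4 computes twisted traces in the minimal representation, which is where $f$ appears. In section 5 we turn this computation into an isomorphism of sheaves and prove the main results. The last section treats the inadmissible characteristics and takes a closer look at $G_2(q)$.

\section{Preliminary Results and Notation}

Fix a prime $\ell\neq p$, an isomorphism $\overline{\mathbb{Q}_\ell}\cong\mathbb{C}$, and a nontrivial additive character $\psi$ of $\F_p$. For a finite field $k$, we write $\psi_k=\psi\circ\Trace_{k/\F_p}$, and $\chi_k$ for the trivial or quadratic character of $k^\times$, according as $\chi$ is trivial or quadratic. The symbols $\cL_{\psi(\cdot)}$ and $\cL_{\chi(\cdot)}$ denote Artin--Schreier and Kummer sheaves. Throughout the paper,
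\[
e:=q^2-q+1,\qquad r:=d+1 .
\]
Let $I(\infty)$ and $P(\infty)$ be the inertia and wild inertia groups of $\A^1/\Fbar$ at infinity. The affine line has no nontrivial tame cover. Hence every finite quotient of its fundamental group is generated by the conjugates of the image of $P(\infty)$.

We use the Fourier transform $\FT(\cP)=R\,\mathrm{pr}_{2!}(\mathrm{pr}_1^*\cP\otimes\cL_\psi)[r]$ between dual vector spaces of dimension $r$, see \cite{Lau}. It is an equivalence on perverse sheaves and raises weights by $r$. It commutes with duality up to $[-1]^*$ and a Tate twist. It exchanges the objects supported at the origin with the geometrically constant ones.

\begin{lem}\label{breaks}
An irreducible lisse sheaf $\cG$ on $\A^1/\Fbar$ whose breaks at $\infty$ are all at most $1$ has rank one.
\end{lem}

\begin{proof}
Otherwise every twist $\cG\otimes\cL_{\psi(ct)}$ has $H^2_c=0$. By the Euler--Poincar\'e formula its Swan conductor is then at least its rank, so all its breaks equal $1$. But a representation of $I(\infty)$ with a break equal to $1$ has such a twist with a smaller break \cite[8.5.7]{K-GKM}.
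\end{proof}

Let $G$ be a simple algebraic group of adjoint type over $\Fbar$, of one of the types in Table \ref{tab}. Let $F$ be a Frobenius map for an $\F_q$-structure on $G$ such that $F^6$ is the standard Frobenius map for $\F_{q^6}$, and put $\Gamma=\mathbf{O}^{p'}(G^F)$. The \emph{Lang torsor} is the Galois cover
\[
G\longrightarrow G,\qquad h\longmapsto h^{-1}F(h),
\]
with group $G^F$ acting on the left. If $k=\F_{q^m}$ with $6\mid m$, and $u=h^{-1}F(h)\in G(k)$, then the Frobenius class of $u$ in $G^F$ is that of
\[
g_u:=F^m(h)h^{-1}.
\]
The map $u\mapsto g_u$ is also Shintani's norm map.

\begin{prop}\label{facts}
\begin{enumerate}[label={\upshape(\alph*)}]
\item Two long root subgroups of $G$ either generate a unipotent group, or have opposite parabolic subgroups as their normalizers.
\item The $F$-fixed points of the unipotent radicals of two opposite proper $F$-stable parabolic subgroups generate $\Gamma$ {\upshape\cite[6.2]{BT}}.
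\item Let $k$ be a finite field of odd order. In the Weil representation of a symplectic group over $k$, an element which stabilizes a Lagrangian subspace $\Lambda$ acts on the line of $\Lambda$-fixed vectors by the quadratic character of its determinant on $\Lambda$ {\upshape\cite[Theorem 2.4]{Ger}}.
\end{enumerate}
\end{prop}

Part (a) follows from the Bruhat decomposition, by which the two subgroups are root subgroups for a common maximal torus.

Suppose that $p$ is admissible. We recall the \emph{minimal character} $\rho=\rho_F$ of $G^F$, see \cite{Lus,Car}. If $G$ is simply laced, the reflection representation of the Weyl group is a family by itself, and $\rho$ is the corresponding unipotent character. If $G$ has type $B_n$, $F_4$ or $G_2$, then $\rho$ is the semisimple character attached to the class of elements of the dual group which have order $2$, $2$, $3$ and centralizer of type $C_1C_{n-1}$, $B_4$, $A_2$, respectively. In every case $\rho$ is real-valued of degree $D$, and its restriction to $\Gamma$ is irreducible and faithful. The characters $\rho_{F^m}$ of $G^{F^m}$ are defined in the same way and are $F$-stable.

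Let a reductive group have connected center, and let $m$ be sufficiently divisible. Then the Shintani descent of an $F$-stable irreducible character of its $F^m$-fixed points is, up to a root of unity, the almost character with the same label. This holds in every characteristic \cite{Sh1,Sh2}; for unipotent characters of the principal series see also \cite[Chapter III]{DM}. Since the minimal character is alone in its family, its almost character is $\pm\rho$. We obtain the following statement.

\begin{thm}\label{shintani}
There is a multiple $m_0$ of $6$ with the following property. Let $k=\F_{q^m}$ with $m_0\mid m$. Let $V$ be a unitary representation of $G(k)$ affording $\rho_{F^m}$, and let $\Phi$ be a unitary operator on $V$ with $\Phi g\Phi^{-1}=F(g)$ for all $g\in G(k)$. Then there is a constant $\epsilon_k$ of absolute value $1$ such that
\[
\Trace(u\Phi\mid V)=\epsilon_k\,\rho(g_u)\qquad\text{for all }u\in G(k).
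\]
\end{thm}

\section{The Cubic Form and a Twisted Frobenius Map}

In this section and the next, $p$ is arbitrary. We regard $G$ as a Chevalley group defined over $\mathbb{Z}$, with Chevalley basis $(e_\alpha)$ and Chevalley involution $\omega:e_\alpha\mapsto-e_{-\alpha}$. We obtain the groups of type $B_n$, $F_4$, $G_2$ from those of type $D_{n+1}$, $E_6$, $D_4$ as the connected fixed point groups of a graph automorphism. Their root vectors are orbit sums of root vectors of the larger group.

The highest root and the unique simple root not orthogonal to it generate a subgroup $\SL_3$ of $G$. Let $E_{ij}$ be its matrix units and $u_{ij}(t)=1+tE_{ij}$. Let $T$ be its diagonal torus, with characters $\varepsilon_1,\varepsilon_2,\varepsilon_3$. On this subgroup $\omega$ is the inverse transpose. Every root of $G$ outside $\SL_3$ restricts to $0$ or to some $\pm\varepsilon_i$ on $T$.

There are $d$ Chevalley basis vectors $b_1,\dots,b_d$ of $T$-weight $\varepsilon_1$. For $x=(x_1,\dots,x_d)$ put
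\[
X_1(x)=\sum_jx_jb_j,\qquad X_i(x)=[E_{i1},X_1(x)]\quad(i=2,3),\qquad Y_i(x)=\omega X_i(x).
\]
Then $\SL_3$ acts on $X_1(x),X_2(x),X_3(x)$ as on the standard basis, and on the $Y_i(x)$ as on the dual basis. Put $u_i(x)=\exp\ad X_i(x)$ and $u_i^*(x)=\exp\ad Y_i(x)$. These are products of commuting root elements, so they make sense in any characteristic.

The twelve nonzero weights of $T$ form a root system of type $G_2$. We number the corresponding vector groups $U_j$, $j\in\mathbb{Z}/12$, so that the weight of $U_j$ has angle $30j$ degrees:
\[
\begin{array}{c|cccccccccccc}
j&-2&-1&0&1&2&3&4&5&6&7&8&9\\ \hline
U_j&u_{32}&u_2^*&u_{12}&u_1&u_{13}&u_3^*&u_{23}&u_2&u_{21}&u_1^*&u_{31}&u_3
\end{array}
\]
Unless $U_i$ and $U_j$ are opposite, their commutator only involves those $U_l$ whose weight is a positive integral combination of theirs. For even $j$, the group $U_j$ is a long root subgroup, and its normalizer is a parabolic subgroup with unipotent radical
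\[
R_j:=U_{j-2}U_{j-1}U_jU_{j+1}U_{j+2}.
\]
The group $U_j$ is central in $R_j$, and $R_j/U_j$ is a vector group.

\begin{lem}\label{cubic}
The order and the signs of the $b_j$ can be chosen so that the following hold, with $N$, $\gamma$ and $\langle\ ,\ \rangle$ as in Table \ref{tab}.
\begin{enumerate}[label={\upshape(\alph*)}]
\item $[Y_2(x),X_1(a)]=\langle a,x\rangle E_{12}$.
\item $(\ad Y_2(x))^2\,Y_3(x)=6N(x)E_{12}$.
\item The permutation $\gamma$ is induced by a graph automorphism of $G$, also denoted by $\gamma$, which fixes $\SL_3$ pointwise and commutes with $\omega$.
\item $u_{32}(-s)\,u_3^*(x)\,u_{32}(s)\in u_2^*(sx)\,u_{12}(s^2N(x))\,U_1U_2U_3$.
\end{enumerate}
\end{lem}

\begin{proof}
We may work over $\mathbb{Q}$. It suffices to treat the simply laced groups, because the other cases follow by restriction to the fixed points of a graph automorphism.

(a) The bracket has the $T$-weight of $E_{12}$, so it is a multiple of $E_{12}$. Considering the weights of a maximal torus, we see that distinct coordinates do not interact. If $X_1(x)=b_j$, then $X_2(x)=\pm e_\beta$ for a root $\beta$, and $b_j=[E_{12},X_2(x)]$. Hence $[Y_2(x),b_j]=[e_{-\beta},[e_\beta,E_{12}]]=E_{12}$.

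(b) Define a cubic form $N'$ by $(\ad Y_2(x))^2Y_3(x)=6N'(x)E_{12}$. Since $Y_3(x)=[Y_2(x),E_{23}]$, it is the coefficient of $E_{12}$ in $\Ad(u_2^*(x))E_{23}$. The root vectors occurring in $Y_2(x)$ commute, and $(\ad e_\beta)^2e_\alpha=0$ for $\alpha\neq-\beta$. So $N'$ is a sum of square-free monomials with coefficients $\pm1$. It is not zero. Indeed, $\Lie(R_2/U_2)$ is irreducible under a Levi subgroup of the normalizer of $U_2$, so it is generated from $E_{23}$ by the operators $\ad Y_2(x)$.

The form $N'$ is invariant under the connected centralizer of $\SL_3$. For $G$ of type $D_n$, $E_6$, $E_7$, $E_8$, this centralizer has type $T_1D_{n-3}$, $A_2A_2$, $A_5$, $E_6$. The space of the $Y_2(x)$ is, respectively, the sum of a line and the natural module, the space of $3\times3$ matrices, the space of alternating $6\times6$ matrices, and a $27$-dimensional module. In each case the weight spaces are lines, and the invariant cubic forms are the multiples of the classical form $N$, which Table \ref{tab} expresses in a basis of weight vectors. Thus $N'(x)=c_0N(c_1x_1,\dots,c_dx_d)$ after reordering. Both $N$ and $N'$ have coefficients $\pm1$, so each $c_i$ may be replaced by its sign. These signs can be absorbed into the $b_j$.

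(c) The pinned graph automorphisms of $D_n$ and $E_6$ fix $\SL_3$ pointwise and commute with $\omega$, and we may start from a Chevalley basis which they permute. They preserve $N'$. We must check that the sign changes in (b) can be made compatibly.

In type $D_4$ we only need to change all signs at once. In type $D_n$, the automorphism exchanges $x_1$ and $x_{-1}$, and we only need to change the signs of $x_0$ and of the $x_i$ with $i>1$. In type $E_6$, the automorphism exchanges the two factors $A_2$. In suitable coordinates with $N'=\det$, it is therefore a signed transposition which fixes the diagonal entries and preserves the determinant. Such a map has the form $A\mapsto\Delta A^t\Delta$, where $\Delta$ is a diagonal sign matrix of determinant $1$. Replacing $A$ by $\Delta A$ turns it into the transposition.

(d) The left side is $\exp(X+Y)$, where $X=\ad Y_2(sx)$ and $Y=\ad Y_3(x)$. By the Zassenhaus formula it equals
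\[
\exp(X)\exp(Y)\exp(-\tfrac12[X,Y])\exp(\tfrac13[Y,[X,Y]]+\tfrac16[X,[X,Y]]).
\]
The terms $Y$, $[X,Y]$ and $[Y,[X,Y]]$ belong to $U_3$, $U_1$ and $U_2$. The last term is $s^2N(x)\ad E_{12}$ by (b), and it commutes with all the others. The coordinates of the left side in $U_{-1}U_0U_1U_2U_3$ are polynomials with integer coefficients, so the formula holds in every characteristic.
\end{proof}

Let $\sigma\in\SL_3$ be the permutation matrix of the cycle $2\mapsto1\mapsto3\mapsto2$, and let $\mathrm{Fr}_q$ be the standard Frobenius map. From now on we take
\[
F=\Ad(\sigma)\circ\omega\circ\gamma\circ\mathrm{Fr}_q .
\]
The four factors commute, so $F^6=\mathrm{Fr}_{q^6}$. Modulo the Weyl group, $\Ad(\sigma)\,\omega\gamma$ acts on the root system as $-\gamma$. The element $-1$ lies in the Weyl group except in types $E_6$ and $D_n$ with $n$ odd. Hence $\Gamma=\mathbf{O}^{p'}(G^F)$ is the group named in Table \ref{tab}. By construction $F(U_j)=U_{j+2}$, and more precisely
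\begin{equation}\label{F}
\begin{gathered}
F(u_{32}(s))=u_{12}(-s^q),\qquad F(u_{12}(t))=u_{13}(-t^q),\qquad F(u_2^*(x))=u_1(\gamma x^{(q)}),\\
F(\diag(h_1,h_2,h_3))=\diag(h_2,h_3,h_1)^{-q}.
\end{gathered}
\end{equation}
We shall study the pullback of the Lang torsor along
\[
u:\A^1\times\A^d\longrightarrow U_0U_1\subset G,\qquad u(t,a)=u_1(a)\,u_{12}(t).
\]

\section{The Wild Inertia Group and the Lang Torsor}

Fix a regular point $a$. Let $\Gamma_a\leq G^F$ be the geometric monodromy group of the Lang torsor along the line $t\mapsto u(t,a)$. It is generated by $p$-subgroups, so $\Gamma_a\leq\Gamma$. We first find the image of $P(\infty)$.

Put $\mathsf n=\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)\oplus(1)\in\SL_3$ and $F'=\Ad(\mathsf n)\circ F$. Choose $h_1\in G(\Fbar)$ with $h_1^{-1}F(h_1)=\mathsf n$, and use it to identify $G^F=h_1G^{F'}h_1^{-1}$ with $G^{F'}$. The map $F'$ preserves $R:=R_2$ and exchanges $U_j$ with $U_{4-j}$. On the coordinates of these groups it acts by $q$th powers, up to sign and up to $\gamma$. We have
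\begin{equation}\label{Fprime}
F'^2(u_1(x))=u_1(\gamma^2x^{(q^2)}),\qquad F'(\diag(h_1,h_2,h_3))=\diag(h_3,h_2,h_1)^{-q}.
\end{equation}

Let $K=\Fbar((1/t))$. Let $\overline K$ be an algebraic closure, with absolute value $|\cdot|$ and valuation ring $\cO$. Choose $\tau\in\overline K$ with $\tau^{q^2-1}=t$.

\begin{prop}\label{local}
Over $K(\tau)$, the Lang torsor at $u(t,a)$ is induced from the Lang torsor of $(R,F')$ at the point
\[
g:=u_1(\tau a)\,u_{12}(-\tau^e).
\]
\end{prop}

\begin{proof}
The element $h_0=\diag(\tau,\tau^{q-1},\tau^{-q})$ satisfies $h_0^{-1}F'(h_0)=\diag(t,t^{-1},1)$, and
\[
u_{12}(t)\,\mathsf n^{-1}=u_{21}(1/t)\,u_{12}(-t)\,\diag(t,t^{-1},1).
\]
It follows that $h_1h'h_0$ lies over $u(t,a)$ in the Lang torsor if and only if
\begin{equation}\label{lang}
h'^{-1}F'(h')=u_1(\tau a)\,u_{21}(\tau^{-e})\,u_{12}(-\tau^e).
\end{equation}
We must show that the small middle factor does not affect the monodromy. Let $h\in R(\overline K)$ be a solution of $h^{-1}F'(h)=g$.

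(1) We first bound $h$. Choose $\lambda\in T(\overline K)$ with $|(\varepsilon_1-\varepsilon_2)(\lambda)|=|\tau|^{e/q^2}$ and $|(\varepsilon_2-\varepsilon_3)(\lambda)|=|\tau|^{e/q}$. The weight of $U_j$ then has absolute value $|\tau|^{l_j}$ at $\lambda$, where $l_{j+6}=-l_j$ and
\[
(l_0,\dots,l_5)=\frac{e}{3q^2}\,(3,\ q+2,\ 3q+3,\ 2q+1,\ 3q,\ q-1).
\]
Put $G_\lambda=\lambda G(\cO)\lambda^{-1}$. An element of $R(\overline K)$ lies in $G_\lambda$ exactly when its coordinates in each $U_j$ have absolute value at most $|\tau|^{l_j}$. For $0\leq j\leq4$ we have $0<l_{4-j}\leq ql_j$. Therefore $F'^{-1}$ preserves $R(\overline K)\cap G_\lambda$, and a high power of $F'^{-1}$ moves any given element of $R(\overline K)$ into $G_\lambda$.

Since $e(q+2)-3q^2=(q-2)(q^2-1)$, we have $l_1\geq1$, so $u_1(\tau a)\in G_\lambda$. As $l_4=e/q$, it follows that $F'^{-1}(g)\in G_\lambda$. Now the identity
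\[
h=F'^{-n}(h)\,F'^{-n}(g)\cdots F'^{-1}(g),
\]
for large $n$, shows that $h\in G_\lambda$.

(2) Put
\[
w=\bigl(hu_1(\tau a)\bigr)\,u_{21}(\tau^{-e})\,\bigl(hu_1(\tau a)\bigr)^{-1}.
\]
We claim that $w\in G(\cO)$, and that its reduction lies in $U_2$. Let $\mathfrak a$ be the ideal of elements of absolute value at most $|\tau|^{-l_2}$, and let $G(\mathfrak a)$ be the corresponding congruence subgroup of $G(\cO)$. We have $e-l_0=e(q^2-1)/q^2\geq l_2$, so $\lambda^{-1}u_{21}(\tau^{-e})\lambda\in G(\mathfrak a)$. By (1) and the normality of $G(\mathfrak a)$, also $\lambda^{-1}w\lambda\in G(\mathfrak a)$. Write this element in the big cell, as a product of a torus element congruent to $1$ and root elements with coordinates in $\mathfrak a$. Conjugation by $\lambda$ multiplies the absolute value of each root coordinate by at most $|\tau|^{l_2}$, with equality only for $U_2$. This proves the claim.

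(3) The Lang map is finite \'etale, and it is surjective on $U_2$. So there is $z\in G(\cO)$ with $z^{-1}F'(z)=w$ whose reduction $\bar z$ lies in $U_2$. Then $h'=zh$ satisfies $h'^{-1}F'(h')=h^{-1}whg$, which is \eqref{lang}. For an automorphism $\delta$ of $\overline K$ over $K(\tau)$, we have
\[
\delta(h')h'^{-1}=\delta(z)\cdot\delta(h)h^{-1}\cdot z^{-1}.
\]
The left side lies in $G^{F'}$, so it equals its own reduction $\bar z\cdot\delta(h)h^{-1}\cdot\bar z^{-1}$. This is $\delta(h)h^{-1}$, because $U_2$ is central in $R$.
\end{proof}

\begin{crl}\label{wild}
The image of $P(\infty)$ is $R^{F'}$, and the image of $I(\infty)$ is not a $p$-group. A representation of the image of $I(\infty)$ which is trivial on $U_2^{F'}$ has all breaks at most $1$.
\end{crl}

\begin{proof}
The map $F'$ defines an $\F_q$-structure on the vector space $R/U_2$. The characters of $(R/U_2)^{F'}=R^{F'}/U_2^{F'}$ are the maps $\psi_{\F_q}\circ\varphi$, where $\varphi$ is an $\F_q$-rational linear form. By Proposition \ref{local}, such a character pulls back over $K(\tau)$ to
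\[
\cL_{\psi(c_1\tau^e+c_2\tau)},\qquad c_1=\pm\varphi(E_{12}),\quad c_2=\pm\varphi(X_1(a)).
\]
Since $e>1$ is prime to $p$, this is trivial only if $c_1=c_2=0$. In that case $\varphi$ vanishes on all $F'$-iterates of $E_{12}$ and $X_1(a)$. By \eqref{Fprime} and the regularity of $a$, these iterates span $R/U_2$, so $\varphi=0$.

Hence the inertia group of $K(\tau)$ maps onto $R^{F'}/U_2^{F'}$. As $U_2$ is central, its image contains the commutator subgroup of $R^{F'}$. This contains $U_2^{F'}$, which is already the commutator subgroup of the Sylow $p$-subgroup $(U_0U_2U_4)^{F'}$ of $\SU_3(q)$. So the image is the $p$-group $R^{F'}$. Since $K(\tau)/K$ is tame, this is also the image of $P(\infty)$.

The characters above have breaks at most $e$ over $K(\tau)$. Over $K$ this gives the bound $e/(q^2-1)\leq1$, which proves the last assertion.

Finally, take a nonzero $\varphi$ vanishing on $U_0$ and $U_4$, so that $c_1=0\neq c_2$. If the image of $I(\infty)$ were a $p$-group, it would equal $R^{F'}$. Then $\varphi$ would give a character of $I(\infty)$ with break $1/(q^2-1)$, contrary to the Hasse--Arf theorem.
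\end{proof}

\begin{thm}\label{generation}
For every row of Table \ref{tab}, every prime $p$, and every regular $a$, we have $\Gamma_a=\Gamma$.
\end{thm}

\begin{proof}
Suppose that $U_2$ generates a unipotent group together with any one of its $\Gamma_a$-conjugates. By the Baer--Suzuki theorem, $U_2^{F'}\leq\mathbf O_p(\Gamma_a)$. By Corollary \ref{wild} and Lemma \ref{breaks}, every irreducible representation of $\Gamma_a/\mathbf O_p(\Gamma_a)$ is then one-dimensional. This quotient is thus abelian and generated by $p$-subgroups, so $\Gamma_a$ is a $p$-group. This contradicts Corollary \ref{wild}.

By Proposition \ref{facts}(a), some $\Gamma_a$-conjugate of the normalizer of $U_2$ is therefore opposite to that normalizer. Both parabolic subgroups are $F'$-stable. By Corollary \ref{wild}, $\Gamma_a$ contains the fixed points of both unipotent radicals. Now apply Proposition \ref{facts}(b).
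\end{proof}

\section{Twisted Traces in the Minimal Representation}

In this section and the next, $p$ is admissible. Let $k$, $V$ and $\Phi$ be as in Theorem \ref{shintani}, so that $|k|\geq64$. We write $(\ ,\ )$ for the inner product on $V$, linear in the first variable, and we identify each subgroup of $G$ with its group of $k$-points. For $y\in k$, let $V_y$ be the subspace on which $u_{12}(t)$ acts by $\psi_k(yt)$.

\begin{lem}\label{model}
Let $y\in k^\times$.
\begin{enumerate}[label={\upshape(\alph*)}]
\item $V_y$ is an irreducible $R_0$-module of dimension $|k|^r$. Its vectors fixed by $U_1U_2$ form a line, spanned by a unit vector $v_y$.
\item The element $\diag(\lambda,\lambda,\lambda^{-2})$ acts on $v_y$ by $\chi_k(\lambda)$, and $U_3$ fixes $v_y$.
\item The vectors $\delta_{y,s,x}=u_{32}(s)\,u_2^*(-x)\,v_y$, for $s\in k$ and $x\in k^d$, form an orthonormal basis of $V_y$. On $\delta_{y,s,x}$, the elements $u_{12}(t)$, $u_1(a)$ and $u_{13}(t)$ act by $\psi_k(yt)$, $\psi_k(y\langle a,x\rangle)$ and $\psi_k(yst)$, respectively.
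\end{enumerate}
\end{lem}

\begin{proof}
(a) By Lemma \ref{cubic}(a) and the admissibility of $p$, the group $R_0$ is a Heisenberg group with center $U_0$. The subgroups $U_1U_2$ and $U_{-2}U_{-1}$ give complementary Lagrangian subspaces. So $V_y$ is a multiple of the Heisenberg representation, which has dimension $|k|^r$. The torus $T$ permutes the $V_y$ with $y\neq0$ transitively, and they are nonzero since $U_0$ acts nontrivially on $V$. The degree of $V$ is obtained from Table \ref{tab} by taking the split group over $k$. It is less than $2(|k|-1)|k|^r$, so the multiplicity is one.

(b) The element in question centralizes $U_0$ and normalizes $U_1U_2$. So it acts on $v_y$ by some character $\nu(\lambda)$. If $p=2$, then $V_y$ is isomorphic to its complex conjugate, since $V$ has a real character. Hence $\nu=\bar\nu$, and $\nu$ is trivial because $|k^\times|$ is odd.

Let $p$ be odd. Let $M$ be the simply connected cover of the subgroup generated by the root subgroups for the roots orthogonal to the root of $U_0$. These roots form a Levi subsystem of corank one, so the cocharacter $\lambda\mapsto\diag(\lambda,\lambda,\lambda^{-2})$ lifts to $M$. The group $M(k)$ is perfect. Its action on $V_y$ is therefore the pullback of the Weil representation, because the two actions can only differ by a linear character. The determinant of our element on $U_1U_2$ is $\lambda^{d+3}$. Proposition \ref{facts}(c) now gives $\nu=\chi_k$.

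The group $U_3$ also centralizes $U_0$ and normalizes $U_1U_2$, so it acts on $v_y$ by a character. This character is invariant under $\diag(\lambda,\lambda,\lambda^{-2})$, which multiplies the coordinates of $U_3$ by $\lambda^2$. Hence it is trivial.

(c) The eigenvalues follow from the relations
\[
u_2^*(x)\,u_1(a)\,u_2^*(-x)=u_1(a)\,u_{12}(\langle a,x\rangle),\qquad u_{32}(-s)\,u_{13}(t)\,u_{32}(s)=u_{13}(t)\,u_{12}(st),
\]
together with $[U_{-2},U_1]=[U_{-1},U_2]=1$. Distinct pairs $(s,x)$ give distinct characters, so we get $|k|^r$ orthonormal vectors.
\end{proof}

\begin{prop}\label{trace}
There are functions $\kappa:k^\times\to\mathbb{C}$ and $\eta:k^d\to\mathbb{C}$ such that
\[
\Trace(u(t,a)\Phi\mid V)=\eta(a)+\sum_{y\in k^\times,\ x\in k^d}\kappa(y)\,\psi_k\bigl(f(y,x)+ty+y\langle a,x\rangle\bigr)
\]
for all $t\in k$ and $a\in k^d$. Moreover, $|\kappa(y)|=|k|^{-r/2}$ and $\kappa(\mu^3y)=\chi_k(\mu^3)\kappa(y)$ for all $y,\mu\in k^\times$.
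\end{prop}

\begin{proof}
We compute the trace in the basis formed by the $\delta_{y,s,x}$ and an orthonormal basis of $V_0$. The contribution of $V_0$ does not depend on $t$, and we call it $\eta(a)$. By Lemma \ref{model}(c), the vector $\delta=\delta_{y,s,x}$ contributes
\[
\psi_k(ty+y\langle a,x\rangle)\,(\Phi\delta,\delta).
\]

(1) By \eqref{F}, the element $u_{13}(t)$ acts on $\Phi\delta$ by $\psi_k(-y^qt)$, whereas it acts on $\delta$ by $\psi_k(yst)$. So $(\Phi\delta,\delta)=0$ unless
\[
s=-y^{q-1},
\]
which we assume from now on. Put $v'=\Phi v_y$. By \eqref{F} we have $\Phi\delta=u_{12}(-s^q)\,u_1(-\gamma x^{(q)})\,v'$. Since $\delta$ is an eigenvector of $U_0U_1$, this gives
\begin{equation}\label{step1}
(\Phi\delta,\delta)=\psi_k\bigl(y^e-y\langle\gamma x^{(q)},x\rangle\bigr)\,(v',\delta).
\end{equation}

(2) Define $\kappa(y)=(v',u_{32}(s)v_y)$. It does not depend on the choice of the unit vector $v_y$. The vector $v_y$ is fixed by $U_1U_2U_3$, so $v'$ is fixed by $U_3U_4U_5$. Hence Lemma \ref{cubic}(d) shows that for any $\xi\in k^d$,
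\[
\kappa(y)=\bigl(v',u_3^*(\xi)\,u_{32}(s)\,v_y\bigr)=\psi_k(-ys^2N(\xi))\,\bigl(v',u_{32}(s)\,u_2^*(s\xi)\,v_y\bigr).
\]
Taking $\xi=-x/s$, we obtain
\begin{equation}\label{step2}
(v',\delta)=\kappa(y)\,\psi_k(-yN(x)/s)=\kappa(y)\,\psi_k(y^{2-q}N(x)).
\end{equation}
Equations \eqref{step1} and \eqref{step2} give the formula for the trace.

(3) The vectors $v'$ and $u_{32}(s)v_y$ lie in the same nontrivial eigenspace of $U_2$. By Lemma \ref{model}(a) and conjugacy, this is an irreducible module for the Heisenberg group $R_2$. They are unit eigenvectors of $U_3U_4$ and $U_0U_1$, which are complementary Lagrangians. Therefore $|\kappa(y)|=|k|^{-r/2}$.

Finally let $h=\diag(\mu^{-q-1},\mu^{2-q},\mu^{2q-1})$. We may take $v_{\mu^3y}=hv_y$, and we have $u_{32}(\mu^{3q-3}s)\,h=h\,u_{32}(s)$. Hence
\[
\kappa(\mu^3y)=\bigl(h^{-1}F(h)\,v',\ u_{32}(s)v_y\bigr).
\]
By \eqref{F}, $h^{-1}F(h)=\diag(\mu^e,\mu^{-2e},\mu^e)$. This is $F(\diag(\lambda,\lambda,\lambda^{-2}))$, where $\lambda^{-q}=\mu^e$. By Lemma \ref{model}(b) it acts on $v'$ by $\chi_k(\lambda)$. Since $\chi_k^2=1$ and $e$ is odd, and $q$ is odd whenever $\chi$ is nontrivial, this equals $\chi_k(\mu^3)$.
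\end{proof}

\section{The Monodromy Groups of the Exponential Sums}

Let $\cM$ be the lisse sheaf on $(\A^1\times\A^d)/\F_{q^6}$ attached to the character $\rho$ and to the pullback of the Lang torsor along $u$. Its trace at $(t,a)$ is $\rho(g_{t,a})$, where $g_{t,a}:=g_{u(t,a)}$.

The group $G^F/\Gamma$ has order prime to $p$, and affine space has no nontrivial Galois cover of degree prime to $p$. So Theorem \ref{generation} shows that the geometric monodromy group of the torsor is $\Gamma$. Since $g_{0,0}=1$, the arithmetic monodromy group is $\Gamma$ as well. Thus $\cM$ is geometrically irreducible, self-dual, and pure of weight $0$.

Give the dual space the coordinates $(y,w)$ and the pairing $ty+\langle a,w\rangle$. Let $\cP$ be the perverse sheaf on it with $\FT(\cP)=\cM[r]$. It is geometrically irreducible and pure of weight $0$. We identify the open set $y\neq0$ with $\cX=\Gm\times\A^d$ by writing $w=yx$, and we put
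\[
\cK=\cL_{\chi(y)}\otimes\cL_{\psi(f(y,x))}\quad\text{on }\cX .
\]

\begin{prop}\label{fourier}
There is a constant $\beta$ with $|\beta|=q^{-3r}$ such that $\cP|_{\cX}\cong\beta^{\deg}\otimes\cK[r]$ over $\F_{q^6}$.
\end{prop}

\begin{proof}
Let $k=\F_{q^m}$ with $m_0\mid m$. By Theorem \ref{shintani}, Proposition \ref{trace} and Fourier inversion, the trace of $\cP$ at a point $(y,x)\in\cX(k)$ is
\begin{equation}\label{traceP}
\epsilon_k^{-1}\,\kappa(y)\,\psi_k(f(y,x)).
\end{equation}
Indeed, the term $\eta(a)$ only contributes to the locus $y=0$.

Choose a dense open set $\Omega\subset\cX$ on which $\cP=\cG[r]$ with $\cG$ lisse. Then $\cG$ is pure of weight $-r$. Take a point of $\Omega(k)$, and let $z_i$ be the Frobenius eigenvalues of $\cG$ there, divided by $|k|^{-r/2}$. They lie on the unit circle. Applying \eqref{traceP} to the extensions of $k$, we get $|\sum_iz_i^n|=1$ for all $n\geq1$. We can choose $n$ so that all the $z_i^n$ are close to $1$. Hence $\cG$ has rank one.

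Now pull $\cG\otimes\cK^{-1}$ back along the map $(\mu,x)\mapsto(\mu^3,x)$. By the last assertion of Proposition \ref{trace}, the trace of the pullback at a $k$-point depends only on $k$. By the Chebotarev density theorem, the pullback is geometrically constant. Hence, geometrically,
\[
\cG\cong\cK\otimes\cL_{\theta(y)}\qquad\text{for a character $\theta$ with }\theta^3=1.
\]
(If $p=3$, the map is a universal homeomorphism and $\theta=1$.) Since $\cP$ is geometrically irreducible, it agrees with $\cK\otimes\cL_{\theta(y)}[r]$ on all of $\cX$.

As $\cM$ is self-dual, the dual of $\cP$ is geometrically isomorphic to $[-1]^*\cP$. On $\cX$, the map $[-1]$ is $(y,x)\mapsto(-y,x)$, and $f(-y,x)=-f(y,x)$ in characteristic $p$. So $[-1]^*\cK$ is geometrically dual to $\cK$. It follows that $\theta=\theta^{-1}$, and therefore $\theta=1$.

Two geometrically isomorphic sheaves of rank one differ by a constant twist $\beta^{\deg}$. The weight of $\cP$ determines $|\beta|$.
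\end{proof}

For $a\in\Fbar^{\,d}$, let $\pi:\cX\times\A^1\to\A^1$ be the projection to the $t$-line, and define
\[
\cS_a^i=R^i\pi_!\bigl(\cK\otimes\cL_{\psi(ty+y\langle a,x\rangle)}\bigr),\qquad \cS_a=\cS_a^{d+1}.
\]
These are sheaves on $\A^1/\F_q(a)$, and the alternating sum of their traces at $t\in k$ is $S_k(t,a)$. Let $\cF_a$ be the quotient of $\cS_a$ by its largest geometrically constant subsheaf.

\begin{thm}\label{main}
Choose a row of Table \ref{tab}, and let $q$ be a power of an admissible prime $p$.
\begin{enumerate}[label={\upshape(\alph*)}]
\item For every $a$, we have $\cS_a^i=0$ for $i\neq d+1$, and $\cS_a$ is lisse on $\A^1$. The sheaf $\cF_a$ is pure of weight $d+1$. It is geometrically isomorphic to the quotient of $\cM|_{\A^1\times\{a\}}$ by its geometric invariants. In particular its geometric monodromy group is finite.
\item If $a$ is regular, then $\cF_a$ is geometrically irreducible of rank $D$. Its geometric monodromy group is $\Gamma$, acting in the minimal representation.
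\end{enumerate}
\end{thm}

\begin{proof}
We work over $\F_{q^6}(a)$. Let $\cM_a$ be the restriction of $\cM$ to $\A^1\times\{a\}$. Let $\cP_a$ be the direct image with compact supports of $\cP\otimes\cL_{\psi(\langle a,w\rangle)}$ on the $y$-line. By proper base change, the one-variable Fourier transform of $\cP_a$ is $\cM_a[1]$. In particular $\cP_a$ is perverse. If $j:\Gm\to\A^1$ is the inclusion, then Proposition \ref{fourier} gives
\[
\FT(j_!j^*\cP_a)\cong\beta^{\deg}\otimes R\pi_!\bigl(\cK\otimes\cL_{\psi(ty+y\langle a,x\rangle)}\bigr)[r+1].
\]

Since $\cM_a$ has finite monodromy, it is the direct sum of its geometric invariants and a sheaf $\cM_a'$ without geometric invariants. Correspondingly, $\cP_a$ is the direct sum of an object supported at $0$ and an object $\cP_a'$ with no nonzero quotient supported at $0$. So we have an exact sequence of perverse sheaves
\[
0\longrightarrow\mathcal Q\longrightarrow j_!j^*\cP_a\longrightarrow\cP_a'\longrightarrow0,
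\]
with $\mathcal Q$ supported at $0$. Taking Fourier transforms, we find that $\cS_a^i=0$ for $i\neq r$, and that there is an exact sequence
\[
0\longrightarrow(\text{geometrically constant})\longrightarrow\cS_a\longrightarrow\beta^{-\deg}\otimes\cM_a'\longrightarrow0 .
\]
Hence $\cS_a$ is lisse and $\cF_a\cong\beta^{-\deg}\otimes\cM_a'$, which proves (a).

If $a$ is regular, then the geometric monodromy group of the torsor along the line is $\Gamma$, by Theorem \ref{generation}. The restriction of $\rho$ to $\Gamma$ is faithful and irreducible of degree $D$. So $\cM_a'=\cM_a$, and (b) follows.
\end{proof}

The same isomorphism evaluates the sums themselves.

\begin{thm}\label{formula}
In the situation of Theorem \ref{main}, there is a sign $\zeta=\pm1$ such that for every extension $k/\F_{q^6}$, of degree $n$ say, and all $t\in k$ and $a\in k^d$,
\[
S_k(t,a)=(-1)^{d+1}\zeta^n\,|k|^{(d+1)/2}\Bigl(\rho(g_{t,a})-\frac1{|k|}\sum_{t'\in k}\rho(g_{t',a})\Bigr).
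\]
In particular, the half Tate twist $\cF_a(\frac{d+1}{2})$ has finite arithmetic monodromy group.
\end{thm}

\begin{proof}
Taking traces in $\FT(\cP)=\cM[r]$ and using Proposition \ref{fourier}, we see that
\[
\rho(g_{t,a})-(-1)^r\beta^nS_k(t,a)
\]
is independent of $t$. We also have $\sum_tS_k(t,a)=0$. This proves the formula with $\zeta=|\beta|/\beta$, and it remains to show that $\beta$ is real.

Take $k=\F_{q^6}$, so that $\chi_k(-1)=1$. The substitution $y\mapsto-y$ shows that $S_k(t,a)$ is real. It is not identically zero, being the Fourier transform of a nonzero function. As $\rho$ is real-valued, $\beta$ is real. The last assertion follows from $\cF_a\cong\beta^{-\deg}\otimes\cM_a'$.
\end{proof}

Thus, for fixed $k$ and $a$, the number of values of $S_k(t,a)$ is at most the number of values of $\rho$, however large $k$ is. These values are all congruent modulo $|k|^{(d+1)/2}$. If $a$ is regular and $k$ grows, the average in Theorem \ref{formula} is $O(|k|^{-1/2})$, and the elements $g_{t,a}$ become equidistributed among the conjugacy classes of $\Gamma$, by the Chebotarev density theorem.

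\section{Small Characteristics and the Sums for \texorpdfstring{$G_2(q)$}{G2(q)}}

We still have to realize $\Omega_{2n+1}(q)\cong\Sp_{2n}(q)$ and $F_4(q)$ for $p=2$, and $G_2(q)$ for $p=3$. Section 3 was valid in every characteristic, so we can use the sums of a simply laced group with a symmetric parameter $a$.

\begin{thm}\label{folded}
Let $q$ be a power of any prime. Take $\gamma=1$, and let $N$ and $a$ be as in one of the following cases.
\begin{enumerate}[label={\upshape(\roman*)}]
\item $N=x_0\sum_{i=1}^{n-2}x_ix_{-i}$ with $n\geq3$, and $a_1=a_{-1}$. The coordinates of $a$ other than $a_{-1}$ are linearly independent over $\F_{q^2}$.
\item $N$ is the determinant on all $3\times3$ matrices, and $a$ is a symmetric matrix. Its six entries on and above the diagonal are linearly independent over $\F_{q^2}$.
\item $N=x_0x_1x_{-1}$ and $a=(1,1,1)$.
\end{enumerate}
Then the geometric monodromy group of $\cF_a$ is $\Omega_{2n+1}(q)$, $F_4(q)$ or $G_2(q)$, respectively.
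\end{thm}

\begin{proof}
The group $G$ has type $D_{n+1}$, $E_6$ or $D_4$, so $p$ is admissible for it. Let $G_1$ be its subgroup of type $B_n$, $F_4$ or $G_2$ from section 2. The map $F$ restricts to the Frobenius map that we chose for $G_1$. The line $t\mapsto u(t,a)$ lies in $G_1$, and $a$ is a regular point for $G_1$.

Along this line, the Lang torsor of $G$ is induced from that of $G_1$. By Theorem \ref{generation}, its geometric monodromy group is $\mathbf O^{p'}(G_1^F)$. This subgroup of $\Gamma$ acts faithfully in the representation $\rho$, and hence on the quotient by its fixed vectors. Now apply Theorem \ref{main}(a).
\end{proof}

For $G_2$ we can also determine the constant part of $\cS_a$. It vanishes when $q\equiv1\bmod 3$, and then the sums are character values without any correction term.

\begin{crl}\label{G2}
Let $p\neq3$. Let $\cS$ be the sheaf on $\A^1/\F_p$ with trace function
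\[
t\in k\longmapsto\sum_{y\in k^\times,\ x\in k}\psi_k\bigl(y^{q^2-q+1}+y^{2-q}x^3-3yx^{q+1}+xy+ty\bigr),
\]
that is, $\cS=\cS_a$ for the last row of Table \ref{tab} and $a=1/3$. Then $\cS$ is lisse of rank $q^3+1$.
\begin{enumerate}[label={\upshape(\alph*)}]
\item If $q\equiv1\bmod3$, then $\cS$ is pure of weight $2$ and geometrically irreducible, with geometric monodromy group $G_2(q)$.
\item If $q\equiv2\bmod3$, then $\cS$ has a geometrically constant subsheaf of rank $2$. The quotient is geometrically irreducible of rank $q^3-1$, with geometric monodromy group $G_2(q)$.
\end{enumerate}
\end{crl}

\begin{proof}
The point $a=1/3$ is regular, so by Theorem \ref{main} we only need to compute the rank of $\cS$. The Newton polygon at infinity of the Laurent polynomial has vertices $(0,0)$, $(e,0)$, $(1,q+1)$ and $(2-q,3)$. Its two edges away from the origin contain no exponents other than their endpoints. Their determinants are $q^3+1$ and $e$, which are prime to $p$. So the polynomial is nondegenerate.

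By \cite[Theorem 1.3]{DL}, the Euler characteristic over $\Gm^2$ is twice the area of the polygon, namely $q^3+1+e$. The locus $x=0$ contributes $-e$. The cohomology is concentrated in degree $2$ by Theorem \ref{main}(a), so the rank is $q^3+1$. Comparing this with $D=q^3\pm1$ completes the proof.
\end{proof}

\end{document}
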